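# Hinted OMv is false for every hint size, and dynamic single-source reachability takes O(n^1.48) time

Claude

*Autonomous unpublished manuscript*

## Abstract

Let A be an n×t matrix and B a t×n matrix, where t = n^τ. There are two obvious ways to answer requests for columns of AB: compute AB in advance, or multiply A by one column of B on demand. The hinted Online Matrix–Vector conjectures say that no algorithm polynomially beats both. We beat both for **every** 0 < τ < 1, whatever the true exponents of matrix multiplication are. This was previously known only for τ up to about 0.172. The proof rests on one polynomial identity.

As a consequence, we improve Sankowski's 2004 algorithm for fully dynamic single-source reachability, which was optimal under one of these conjectures. With current matrix multiplication bounds, his algorithm takes n^{3/2+o(1)} time per operation, and it would do no better if ω = 2. Ours takes O(n^{1.48}) time in the worst case. The same bound holds for partially retroactive reachability.

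## 1. Introduction

Henzinger and Wu [HW] ask how fast one can maintain a graph whose update history may be edited. For fully retroactive connectivity they show that essentially linear time is necessary, assuming the Online Matrix–Vector (OMv) conjecture [HKNS]. Behind this and many other dynamic lower bounds is one question: must a data structure either recompute its answers after a batch of changes, or scan the changes at query time?

For directed reachability the question arises already under *partial* retroactivity, where queries concern only the present graph. As [HW] observe, that model is equivalent to the fully dynamic one. Van den Brand, Nanongkai and Saranurak [BNS] formalized the question there through three *hinted* OMv conjectures. We show that in this setting the answer is no.

### 1.1 The conjectures and previous results

Let ω(x,y,z) be the exponent of multiplying an n^x×n^y matrix by an n^y×n^z matrix. The following problems are over the Boolean semiring. Put t = n^τ and t_i = n^{τ_i}, with all these exponents in (0,1). Phase 1 may take polynomial time.

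- **v-hinted Mv.** Phase 1 gives an n×t matrix M. Phase 2 gives a t×n matrix V. Phase 3 asks for one column of MV.
- **Mv-hinted Mv.** Phase 1 gives an n×n matrix N and a t×n matrix V. Phase 2 gives I ∈ [n]^t. Phase 3 asks for one column of N_{[n],I}V.
- **uMv-hinted uMv.** Phase 1 gives matrices U, N, V of sizes n×t₁, n×n, t₂×n. Phase 2 gives I ∈ [n]^{t₁}. Phase 3 gives J ∈ [n]^{t₂}. Phase 4 asks for one entry of UN_{I,J}V.

Conjectures 5.2 and 5.7 of [BNS] concern the first two problems. They say that Phases 2 and 3 cannot simultaneously be polynomially faster than n^{ω(1,τ,1)} and n^{1+τ}. Conjecture 5.12 says that, in the third problem, Phases 2, 3 and 4 cannot simultaneously be polynomially faster than n^{ω(1,τ₁,1)}, n^{ω(τ₁,τ₂,1)} and n^{τ₁+τ₂}.

Alman and Vassilevska Williams [AV] recently refuted these conjectures for thin hints: τ < 0.1204, or τ₁ < 0.1204τ₂. The constant was then raised to about 0.172 [Thin]. The main dynamic lower bounds use τ ≥ 1/2, and [AV] point out that those bounds are unaffected.

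Define μ by ω(1,μ,1) = 1+2μ, so that 1/2 ≤ μ < 1. Sankowski [San], building on Demetrescu and Italiano [DI], supports edge updates and single-source reachability queries in time n^{1+μ+o(1)}. To my knowledge, every later improvement of this bound has come from faster matrix multiplication. The bound is optimal under the Mv-hinted Mv conjecture [BNS]. Recent matrix multiplication results [OAI, Uzn] give μ = 1/2, the smallest possible value.

### 1.2 New results

Throughout, F = F_p for a prime p with n ≤ p ≤ n^{O(1)}.

**Theorem 1.** Fix x, y, z > 0 with y < min(x,z). There is ε > 0 with the following property. An n^x×n^y matrix A and an n^y×n^z matrix B over F can be preprocessed deterministically in time O(n^{ω(x,y,z)−ε}). Any column of AB can then be computed in time O(n^{x+y−ε}).

**Corollary 2.** The v-hinted Mv and Mv-hinted Mv conjectures are false for every τ ∈ (0,1). The uMv-hinted uMv conjecture is false whenever τ₁ ≠ τ₂.

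**Theorem 3.** For some ε > 0, both problems below can be solved with polynomial initialization time and worst-case time O(n^{1+μ−ε}) per operation. Using the matrix multiplication bound (F3) of Section 2, the time per operation is **O(n^{1.48})**.

- **(a)** Maintain an n×n matrix over F under entry changes that keep it nonsingular, and report any row or column of its inverse. The algorithm is deterministic.
- **(b)** Maintain an n-vertex directed graph under edge insertions and deletions. Given a vertex, report all vertices it reaches and all vertices that reach it. The algorithm is correct with high probability over any fixed polynomial number of operations, even if these depend on earlier answers.

Part (b) covers single-source reachability, strong connectivity, and the strongly connected component of a given vertex. It also gives partially retroactive reachability, because creating or cancelling one past update changes the present graph by at most one edge.

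For a numerical example of Theorem 1, take τ = 1/2. The conjectures predict preprocessing time n^{2−o(1)} or query time n^{3/2−o(1)}. Section 5 achieves O(n^{1.98}) and O(n^{1.46}).

**What is not proved.** The method needs B before the query arrives. It does not refute the unhinted OMv conjecture, so the lower bounds of [HW] stand. It leaves the case τ₁ = τ₂ open. It also does not improve dynamic determinant or reachability between a single pair of vertices.

### 1.3 The idea

Cut AB into a×a tiles. For each tile C, store only C+Cᵀ, which is about half as many numbers. Column j of C is then a stored column minus row j of C.

A column query therefore needs row j of every tile in one column of tiles. These rows involve only a 1/a fraction of the rows of A. Together they form a matrix–matrix product. For small a, fast rectangular multiplication computes this product in roughly the time needed to read that fraction of A.

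This speeds up queries polynomially, but saves only a factor of two in what is stored. Lemma 4 replaces the factor two by almost a, while still reading a polynomially small fraction of A.

The transposition step is a form of the swap identity in Fischer's hyperclique algorithm [Fis], which he also traces to Anthropic's ETH refutation. Storing part of a bilinear algorithm and finishing it at query time comes from [AV]. The degree split in Lemma 4 follows Croot, Lev and Pach [CLP]. Recovering a column from small projections of the others is analogous to repair in regenerating codes [DGWWR].

## 2. Preliminaries

We use a word RAM with O(log n)-bit words. We assume n is large and round dimensions to integers.

The exponents ω(x,y,z) are those of characteristic zero. For every δ > 0, a fixed bilinear scheme with rational coefficients gives time O(n^{ω(x,y,z)+δ}). The scheme works over F once p exceeds its denominators. We use the following facts.

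**(F1)** The function ω is symmetric, homogeneous, subadditive, nondecreasing and continuous [LR]. In particular it is convex. Also ω(x,y,z) ≥ x+z and ω(0,y,z) = y+z. Finally, ω(1,1,1) < 2.38 [CW].

**(F2)** ω(1,1,0.17) = 2 [Cop]. By subadditivity, ω(x,y,z) = x+y whenever x ≥ y and z ≤ 0.17y.

**(F3)** ω(1,k,1) = 2 for k ≤ 1/2, and ω(1,k,1) ≤ 1+k+1/(4k) for k ≥ 1/2. This is due to Uznański [Uzn], extending [OAI]. Thus (F2) holds with 1/2 in place of 0.17, and

$$\omega(x,y,x)\le x+y+\frac{x^2}{4y}\qquad\text{for } y\ge x/2 .$$

Fact (F3) comes from a recent preprint. We use it only for the explicit numerical exponents. Theorem 1, Corollary 2 and the bound n^{1+μ−ε} do not depend on it.

## 3. An identity for the columns of an outer product

The symbol ∘ denotes the entrywise product of vectors.

**Lemma 4.** Let m ≥ 1 and 0 ≤ u < e be integers with 2e < p. Put

$$a=\binom{m+e-1}{e},\qquad w=\binom{m+e-u-1}{m},\qquad r=\sum_{k=0}^{u}\binom{m+k-1}{k}\binom{m+2e-k}{m},$$

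and let R = r+aw. There are matrices G, H ∈ F^{r×a}, matrices W₁,…,W_a ∈ F^{w×a}, and linear maps L₁,…,L_a : F^r ⊕ F^{w×a} → F^a such that

$$\beta_j\,\alpha=L_j\big(G\alpha\circ H\beta,\;\; W_j\,\alpha\beta^{\mathsf T}\big)\tag{1}$$

for all α, β ∈ F^a and all j. All these maps can be constructed in time aR³·poly(m,e).

The first argument of L_j uses r multiplications and does not depend on j. The second uses only w linear forms in α.

**Proof.** Let X = (X₁,…,X_m). For a vector i of m nonnegative integers, write

$$|i|=\sum_s i_s,\qquad X^i=\prod_s X_s^{i_s},\qquad \binom Xi=\prod_s\binom{X_s}{i_s}.$$

*Interpolation.* For d < p, let Δ_d = {i : |i| ≤ d}. For i, j ∈ Δ_d, the value $\binom ji$ is 1 if i = j, and it is 0 unless i ≤ j coordinatewise. The matrix of these values is therefore unitriangular in a suitable order. The polynomials of degree at most d form a space of dimension $|\Delta_d|=\binom{m+d}{m}$. Hence evaluation on Δ_d is a linear bijection from that space to F^{Δ_d}.

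*Encoding.* Index the coordinates of α and β by E = {i : |i| = e}, which has a elements. Define

$$f(X)=\sum_{i\in E}\alpha_iX^i,\qquad g(X)=\sum_{i\in E}\beta_i\binom Xi .$$

The polynomial f is homogeneous of degree e, and g has degree at most e. Distinct elements of E are incomparable, so g(j) = β_j for every j ∈ E.

Expand

$$f(X+Y)=\sum_{|\kappa|\le e} f_\kappa(X)\,Y^\kappa .$$

Each f_κ is homogeneous of degree e−|κ| and depends linearly on α.

*The first argument.* Index the rows of G and H by the pairs (κ,q) with |κ| ≤ u and q ∈ Δ_{2e−|κ|}. There are r such pairs. Set

$$(G\alpha)_{\kappa,q}=f_\kappa(q),\qquad (H\beta)_{\kappa,q}=g(q).$$

The product f_κg has degree at most 2e−|κ|. By interpolation, Gα∘Hβ linearly determines f_κg for every |κ| ≤ u.

*The second argument.* For j ∈ E, put

$$\ell_j(X)=\sum_{|\kappa|>u}(-j)^\kappa f_\kappa(X).$$

This polynomial has degree at most e−u−1, so it has w coefficients. Let W_jα be its coefficient vector. The product ℓ_j g is bilinear in W_jα and β. It is therefore a linear function of the matrix W_jαβᵀ.

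*Decoding.* Substituting Y = −j and multiplying by g gives

$$f(X-j)\,g(X)=\sum_{|\kappa|\le u}(-j)^\kappa\,(f_\kappa g)(X)\;+\;(\ell_jg)(X).$$

So the two arguments linearly determine the left side. Replacing X by X+j turns it into f(X)g(X+j). Since f is homogeneous of degree e, the degree-e part of this polynomial is

$$f(X)\,g(j)=\sum_{i\in E}\beta_j\alpha_iX^i .$$

Reading off its coefficients defines L_j and proves (1).

*Construction time.* Every space used above has dimension at most R. In particular, $\binom{m+2e}{m}$ is the k = 0 term of r. Each L_j is a composition of a constant number of linear maps between these spaces. The interpolation map is found by Gaussian elimination. Each entry of the other maps, and of G, H and W_j, is computable in time poly(m,e). ∎

Call a pair (σ,λ), with 1 < σ < 2 and 0 < λ < 1, **admissible** if the following holds. For every fixed γ > 0, one can choose m, e, u = O(log n) in Lemma 4 so that

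$$a=n^{\gamma+o(1)},\qquad r\le a^{\sigma+o(1)},\qquad w\le a^{\lambda+o(1)} .$$

**Lemma 5.**

1. For every σ ∈ (1,2), some pair (σ,λ) is admissible.
2. The pairs (1.707, 0.892) and (1.791, 0.831) are admissible.

**Proof.** Let S(v) = (1+v)ln(1+v) − v ln v, with S(0) = 0. This function is continuous, strictly increasing and concave. Stirling's formula gives

$$\ln\binom{m+k}{m}=m\,S(k/m)+O(\log m),$$

uniformly for 0 ≤ k ≤ O(m). The same estimate holds for $\binom{m+k-1}{k}=\frac{m}{m+k}\binom{m+k}{m}$.

Fix 0 < η < θ, and take

$$m=\lfloor\gamma\ln n/S(\theta)\rfloor,\qquad e=\lfloor\theta m\rfloor,\qquad u=\lfloor\eta m\rfloor .$$

Then a = n^{γ+o(1)}. By concavity, S(v)+S(2θ−v) is nondecreasing on [0,θ]. Therefore r ≤ a^{σ₀+o(1)} and w ≤ a^{λ₀+o(1)}, where

$$\sigma_0=\frac{S(\eta)+S(2\theta-\eta)}{S(\theta)},\qquad \lambda_0=\frac{S(\theta-\eta)}{S(\theta)}<1 .$$

For part 1, note that S(v) = ln v + 1 + o(1) as v → ∞. Choose θ so large that S(2θ) < σS(θ). Then choose η so small that σ₀ < σ.

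For part 2, take θ = 1, so that S(θ) = 2 ln 2. The rounded values are:

| η | S(η) | S(2−η) | S(1−η) | σ₀ | λ₀ |
|---|---|---|---|---|---|
| 0.2 | 0.54067 | 1.82492 | 1.23653 | 1.70641 | 0.89197 |
| 0.3 | 0.70227 | 1.77971 | 1.15174 | 1.79037 | 0.83081 |

This proves part 2. ∎

## 4. Column queries to a matrix product

**Proposition 6.** Let (σ,λ) be admissible, and put ρ = max(σ, 1+λ) < 2. Fix x, y, z > 0 and 0 < γ < min(x,z). Define

$$P=\max\big\{\,7\gamma,\ \ \max(x,z)+y+\rho\gamma,\ \ \sigma\gamma+\omega(x-\gamma,\,y,\,z-\gamma)\,\big\},$$

$$Q=\max\big\{\,\omega(x-(1-\lambda)\gamma,\,y,\,\gamma),\ \ x+\rho\gamma\,\big\}.$$

For every δ > 0, an n^x×n^y matrix A and an n^y×n^z matrix B can be preprocessed deterministically in time O(n^{P+δ}). Any column of AB can then be computed in time O(n^{Q+δ}).

**Proof.** Write the dimensions as M×t and t×N. Construct the maps of Lemma 4 with a = n^{γ+o(1)}. Since R ≤ n^{ργ+o(1)}, this takes time at most n^{7γ+o(1)}.

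Pad M and N to multiples of a. Split A into blocks A_I ∈ F^{a×t}, and split B into blocks B_J ∈ F^{t×a}.

*Preprocessing.*

1. Compute GA_I, B_JHᵀ and W_jA_I for all I, J and j. Naive multiplication takes time O((M+N)tR).

2. For all I, J and s ∈ [r], compute

$$D_{IJ}[s]=\sum_{k=1}^{t}(GA_I)_{s,k}\,(B_JH^{\mathsf T})_{k,s}.$$

For fixed s, these values form the product of an (M/a)×t matrix and a t×(N/a) matrix. Compute the r products by fast matrix multiplication.

The construction and these two steps account for the three terms of P.

*Query.* Suppose the requested column is column j of block J. Apply (1) with α equal to column k of A_I and βᵀ equal to row k of B_J. Sum over k. By linearity of L_j,

$$\text{column } j \text{ of } A_IB_J\;=\;L_j\big(D_{IJ},\;W_jA_IB_J\big).\tag{2}$$

Stack the stored matrices W_jA_I over all I. The result is an (Mw/a)×t matrix. Multiply it by the t×a matrix B_J using fast matrix multiplication. This yields all the matrices W_jA_IB_J and accounts for the first term of Q.

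Now evaluate (2) naively for every I. This takes time O((M/a)·aR) = O(MR), which accounts for the second term. ∎

**Proof of Theorem 1.** Let s = min(x,z) and c = 2−y/s. By assumption, 1 < c < 2. Use Lemma 5 to choose an admissible pair with σ < c.

The function φ(γ) = ω(x−γ, y, z−γ) is convex on [0,s]. By (F1),

$$\varphi(0)\ge x+z,\qquad \varphi(s)=y+x+z-2s .$$

Thus φ(0)−φ(s) ≥ 2s−y = cs. Convexity then gives φ(γ) ≤ φ(0)−cγ for 0 ≤ γ ≤ s. The third term of P is therefore at most

$$\omega(x,y,z)-(c-\sigma)\gamma .$$

We also have max(x,z)+y < x+z ≤ ω(x,y,z). So for small γ > 0, the other two terms of P are strictly below ω(x,y,z) as well.

For small γ, we have x−(1−λ)γ ≥ y and γ ≤ 0.17y. By (F2), the first term of Q then equals x+y−(1−λ)γ. The second term is at most x+2γ < x+y.

Hence some fixed γ > 0 gives both P < ω(x,y,z) and Q < x+y. Choose δ and ε small enough to fit in these gaps. ∎

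**Proof of Corollary 2.** In Phase 1, find a prime p ∈ [n,2n]. Each entry of the integer products used below is less than n. Its residue modulo p therefore determines the Boolean value.

For the first two problems, both factors are known in Phase 2. Extracting N_{[n],I} takes time O(nt), which is polynomially less than n². Apply Theorem 1 with (x,y,z) = (1,τ,1).

For the third problem, do nothing in Phase 2 except store I. Suppose τ₂ < τ₁. In Phase 3, extract N_{I,J} in time O(t₁t₂), and apply Theorem 1 to the product N_{I,J}V with (x,y,z) = (τ₁,τ₂,1). Since τ₁+τ₂ < ω(τ₁,τ₂,1), this phase is polynomially faster than n^{ω(τ₁,τ₂,1)}.

To answer entry (i,j) in Phase 4, obtain column j of that product in time O(n^{τ₁+τ₂−ε}). Then take its Boolean inner product with row i of U in time O(t₁).

If τ₁ < τ₂, use the product N_{I,J}ᵀUᵀ in the same way. ∎

## 5. Dynamic matrix inverse and reachability

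We first maintain a matrix under rank-one updates. Batching such updates is the approach of [DI, San]. Spreading the work over later operations is the standard method of [OvL].

**Lemma 7.** Fix 0 < y₁ < … < y_h < 1. Suppose that for each ℓ < h, products of shape n×n^{y_ℓ}×n can be preprocessed in time O(n^{P_ℓ}) for column queries in time O(n^{Q_ℓ}). Put

$$\Theta=\max\Big\{1+y_1,\ \ \omega(1,y_h,1)-y_h,\ \ \max_{\ell<h}(P_\ell-y_\ell),\ \ \max_{\ell<h}(Q_\ell+y_{\ell+1}-y_\ell)\Big\}.$$

Then an n×n matrix Y can be maintained under updates Y ← Y+uvᵀ, row queries and column queries. For every fixed δ > 0, each operation takes worst-case time O(n^{Θ+δ}).

**Proof.** We describe column queries. A second copy of the structure, for Yᵀ, handles row queries.

Let d_ℓ be the largest power of two that is at most n^{y_ℓ}. A *level-ℓ block* consists of the updates numbered (b−1)d_ℓ+1,…,bd_ℓ, for some b ≥ 1. The sum of these updates is the product of an n×d_ℓ matrix and a d_ℓ×n matrix.

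When a block is complete, start a job for it. Spread the job evenly over the next d_ℓ updates.

- For ℓ < h, the job preprocesses the block's product for column queries.
- For ℓ = h, the job writes a new explicit copy of Y as it stood at the end of the block. It adds the block's product to the preceding explicit copy, which is ready when the job starts.

The second and third terms of Θ cover the work per update.

Suppose T updates have occurred. Let T_ℓ = max{0, d_ℓ(⌊T/d_ℓ⌋−1)}. All level-ℓ blocks ending at or before T_ℓ have finished their jobs. Since d_ℓ divides d_{ℓ+1}, we have

$$T_h\le\dots\le T_1\le T,\qquad T-T_\ell<2d_\ell,$$

and T_{ℓ+1} is a multiple of d_ℓ.

To answer a query, add up three contributions:

1. The column of the explicit copy at time T_h. This takes time O(n).
2. For each ℓ < h, the columns of the level-ℓ blocks that partition (T_{ℓ+1}, T_ℓ]. There are fewer than 2d_{ℓ+1}/d_ℓ such blocks, and each costs O(n^{Q_ℓ}).
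3. The columns of the fewer than 2d₁ updates after T₁. Each costs O(n).

The first and fourth terms of Θ cover this work. ∎

We apply the lemma in two ways.

### 5.1 An improvement for any matrix multiplication exponents

Take ε from Theorem 1 for (1,μ,1), and decrease it so that ε < 1−μ. Set

$$h=2,\qquad y_1=\mu-\varepsilon/2,\qquad y_2=\mu+\varepsilon/4 .$$

Padding the inner dimension with zeros gives P₁ = 1+2μ−ε and Q₁ = 1+μ−ε. Therefore

$$1+y_1=P_1-y_1=1+\mu-\varepsilon/2,\qquad Q_1+y_2-y_1=1+\mu-\varepsilon/4 .$$

For the remaining term, put ζ = (ω(1,1,1)−1−2μ)/(1−μ). We have ζ < 1, because ω(1,1,1) < 2.5 ≤ 2+μ. Convexity on [μ,1] gives

$$\omega(1,y_2,1)-y_2\le 1+\mu-(1-\zeta)\varepsilon/4 .$$

Hence Θ < 1+μ.

### 5.2 The exponent 1.48

Take h = 3 and (y₁,y₂,y₃) = (0.479, 0.502, 0.521). At levels 1 and 2, apply Proposition 6 with x = z = 1 and the parameters below.

In both cases γ ≤ y/2, 1−(1−λ)γ ≥ y and y ≥ (1−γ)/2. So (F3) gives

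$$\omega(1-(1-\lambda)\gamma,\,y,\,\gamma)=1+y-(1-\lambda)\gamma,$$

$$\omega(1-\gamma,\,y,\,1-\gamma)\le 1-\gamma+y+\frac{(1-\gamma)^2}{4y}.$$

The terms of P and Q, rounded up, are:

| | Level 1 | Level 2 |
|---|---|---|
| y | 0.479 | 0.502 |
| γ | 0.23 | 0.25 |
| (σ,λ) | (1.707, 0.892) | (1.791, 0.831) |
| 7γ | 1.61 | 1.75 |
| 1+y+ργ | 1.9142 | 1.9598 |
| σγ+ω(1−γ,y,1−γ) | 1.9511 | 1.9799 |
| 1+y−(1−λ)γ | 1.4542 | 1.4598 |
| 1+ργ | 1.4352 | 1.4578 |

We may therefore take (P₁,Q₁) = (1.952, 1.455) and (P₂,Q₂) = (1.98, 1.46). By padding, the second pair also proves the example for τ = 1/2 in Section 1.2.

The terms of Θ are:

- 1+y₁ = 1.479;
- ω(1,y₃,1)−y₃ ≤ 1+1/(4·0.521) < 1.4799;
- P₁−y₁ = 1.473 and P₂−y₂ = 1.478;
- Q₁+y₂−y₁ = 1.478 and Q₂+y₃−y₂ = 1.479.

Hence Θ < 1.48.

### 5.3 Proof of Theorem 3

It remains to reduce both problems to Lemma 7. These reductions are Sankowski's [San].

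**(a)** Let K be the maintained matrix. Compute Y = K⁻¹ at initialization, and store it using Lemma 7. If entry (i,j) of K increases by b, the Sherman–Morrison formula gives the new inverse as

$$Y-\frac{b}{1+bY_{ji}}\;Y_{\ast,i}\,Y_{j,\ast}.$$

The denominator is the ratio of the new determinant to the old one, so it is nonzero. An entry change thus costs one column query, one row query and one rank-one update.

**(b)** Suppose there are at most n^C operations, and take a prime p of order n^{C+5}. For each ordered pair of distinct vertices, choose an independent uniform value z_{ij} ∈ F. Let Z_{ij} = z_{ij} if edge (i,j) is present, and let Z_{ij} = 0 otherwise.

Maintain (I−Z)⁻¹ by part (a). Each edge update changes one entry of I−Z. To answer a query at vertex s, report the nonzero positions of row s and of column s.

For correctness, fix a graph and regard the z_{ij} as indeterminates. The polynomial det(I−Z) has constant term 1. As formal power series,

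$$\operatorname{adj}(I-Z)=\det(I-Z)\sum_{k\ge0}Z^k .$$

Entry (s,v) of the sum is zero if s does not reach v. Otherwise it contains the monomial of a simple path from s to v, with coefficient 1. So entry (s,v) of the adjugate is a nonzero polynomial exactly when s reaches v.

The determinant and the adjugate entries have degree at most n. By the Schwartz–Zippel lemma, the probability that any nonzero one among them vanishes at the chosen values is at most (n²+1)n/p. Now take a union bound over a fixed sequence of operations. With probability 1−O(n⁻²), every matrix in the sequence is nonsingular and every answer is correct.

For an adaptive adversary, fix its random choices and consider the operations it issues when all answers are correct. Correct answers depend only on the graph, so this sequence is independent of the z_{ij}. If the algorithm does not fail on this sequence, the actual interaction follows it exactly. The same failure bound therefore applies. ∎
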